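\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\bn}{\mathbf n}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sExt}{\mathcal Ext}
\DeclareMathOperator{\pExp}{Exp}
\DeclareMathOperator{\pLog}{Log}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}

\title[Counting points in all Hitchin fibers]{Counting points in all Hitchin fibers (arbitrary curves on surfaces)}
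\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mellit's hook formula counts indecomposable bundles and Higgs bundles on a smooth curve over a finite field. We extend it to sheaves supported on an arbitrary projective curve in a smooth surface. The curve may be singular, reducible and non-reduced, and there is no condition on the characteristic. The answer is a sum over partitions placed at the vertices of the resolution graph, with a Macdonald polynomial on each edge. In particular, we obtain a closed formula for the number of points and the $E$-polynomial of every fiber of the Hitchin map for $GL_r$ in coprime degree.
\end{abstract}

\maketitle

\section{Introduction}
Let $C$ be a smooth projective curve of genus $g$ over $\FF_q$ with Frobenius eigenvalues $\alpha_i$, $q/\alpha_i$ $(1\leq i\leq g)$. For a partition $\lambda$, with arm and leg lengths $a=a(\square)$ and $l=l(\square)$, put
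\[
\Omega^g_\lambda(q,z,\alpha)=\prod_{\square\in\lambda}\frac{\prod_{i=1}^g(z^{a+1}-\alpha_iq^l)(z^a-\alpha_i^{-1}q^{l+1})}{(z^{a+1}-q^l)(z^a-q^{l+1})}.
\]
Starting from a formula of Schiffmann \cite{Sch}, Mellit \cite{M2} proved that the coefficient of $T^r$ in
\[
(q-1)(1-z)\pLog\sum_\lambda\Omega^g_\lambda T^{|\lambda|}
\]
is a Laurent polynomial, and that its value at $z=1$ is the number of absolutely indecomposable bundles of rank $r$ and any given degree. This also gives the number of stable Higgs bundles in coprime degree.

The objects counted in the proof are bundles with a nilpotent endomorphism, that is, sheaves on $C\times\mathbb A^1$ supported on $C\times\{0\}$. We replace this pair by any smooth quasi-projective surface $S$ over $\FF_q$ and any reduced projective curve $\Sigma\subset S$. Sheaves are only required to be supported on $\Sigma$ as a set, so the cycle $[F]$ of a sheaf can be any effective divisor $\beta$ with support in $\Sigma$.

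Choose a sequence of point blow-ups $p:S'\to S$, with centers over $\Sigma$, such that $p^{-1}(\Sigma)$ has simple normal crossings. To keep the introduction short we suppose here that all its geometric components and nodes are defined over $\FF_q$. This assumption is removed in Theorem \ref{thm:general}.

Attach a positive integer $h(C)$ to each component $C$ of $\Sigma$ and extend $h$ additively. The slope of a pure one-dimensional sheaf is $\chi(F)/h([F])$, and its weight is
\[
\wt(F)=\frac{\epsilon([F])\,T^{[F]}z^{\chi(F)}}{|\Aut F|},\qquad
\epsilon(\beta)=(-1)^{\beta^2}q^{-\beta(\beta+K_S)/2}.
\]
Let $Z^+$ be the sum of the weights of the pure sheaves whose Harder--Narasimhan slopes are all $\geq0$. Let $Z^{ss}_s$ be the sum over the semistable sheaves of slope $s$. The zero sheaf is included in both. Define numbers $A^+_{\beta,d}$ and $A^{ss}_{\beta,d}$ by
\begin{equation}\label{eq:A}
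\begin{aligned}
(q-1)\pLog Z^+&=\sum_{\beta,d}\epsilon(\beta)A^+_{\beta,d}T^\beta z^d,\\
(q-1)\sum_s\pLog Z^{ss}_s&=\sum_{\beta,d}\epsilon(\beta)A^{ss}_{\beta,d}T^\beta z^d,
\end{aligned}
\end{equation}
where the $n$-th Adams operation in $\pLog$ includes passing to $\FF_{q^n}$.

For $S=C\times\mathbb A^1$ and $d\gg0$, the number $A^+_{rC,d}$ counts absolutely indecomposable bundles of rank $r$ and Euler characteristic $d$, by \cite{Sch}. For any $S$, if $d\,h(\gamma)/h(\beta)\notin\ZZ$ for all divisors $0<\gamma<\beta$ over $\overline\FF_q$, then $A^{ss}_{\beta,d}$ is the number of stable sheaves with cycle $\beta$ and Euler characteristic $d$.

Now let $\Gamma$ be a finite graph without loops, with multiple edges allowed. Suppose each vertex $v$ carries integers $g_v\geq0$, $b_v$ and variables $\alpha_v=(\alpha_{v,1},\ldots,\alpha_{v,g_v})$. Write $\tilde H_\lambda[X]=\tilde H_\lambda[X;z,q]$ for the modified Macdonald polynomial, so that $\tilde H_{(2)}=s_2+zs_{11}$. Put
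\[
\nabla_\lambda=\prod_{\square\in\lambda}(-z^aq^l),\qquad
B^*_\mu=\sum_{i\geq1}\sum_{j=1}^{\mu_i}q^{1-i}z^{1-j},
\]
\[
\Xi_\mu=1-(1-q^{-1})(1-z^{-1})B^*_\mu,\qquad
\Theta_{\lambda\mu}=\tilde H_\lambda[\Xi_\mu].
\]
Macdonald--Koornwinder duality \cite{GHT} gives $\Theta_{\lambda\mu}=\Theta_{\mu\lambda}$. Summing over all ways to place a partition $\lambda_v$ at each vertex, define
\[
\Omega_\Gamma=\sum_{(\lambda_v)}\;\prod_v\Omega^{g_v}_{\lambda_v}(q,z,\alpha_v)\,\nabla_{\lambda_v}^{-b_v}\,T_v^{|\lambda_v|}\prod_{\text{edges }vw}\Theta_{\lambda_v\lambda_w},
\]
\[
(q-1)(1-z)\pLog\Omega_\Gamma=\sum_{\bn=(n_v)}H_{\Gamma,\bn}(q,z,\alpha)\prod_vT_v^{n_v}.
\]

\begin{thm}\label{thm:intro}
\begin{enumerate}
\item For all $\Gamma$ and $\bn$, the function $H_{\Gamma,\bn}$ is a Laurent polynomial in $q$, $z$ and the $\alpha_{v,i}$ with integer coefficients. It is symmetric in $q$ and $z$.
\item Let $\Gamma$ be the dual graph of $p^{-1}(\Sigma)=\bigcup C_v$, where $C_v$ has genus $g_v$, self-intersection $b_v$ and Frobenius eigenvalues $\alpha_{v,i}$, $q/\alpha_{v,i}$. Write $p^*\beta=\sum n_vC_v$. Then for all $d\gg0$
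\begin{equation}\label{eq:main}
A^+_{\beta,d}=(-1)^{\beta^2}\,q^{\sum_vb_v\binom{n_v}2+\sum_{\text{\rm edges }vw}n_vn_w}\,H_{\Gamma,\bn}(q,1,\alpha).
\end{equation}
\item If $K_S\cdot C\leq0$ for each component $C$ of $\Sigma$, then $A^{ss}_{\beta,d}$ equals the right hand side of \eqref{eq:main} for all $d\in\ZZ$ and all $h$.
\end{enumerate}
\end{thm}

Mellit's theorem is the case of one vertex with $b=0$. The hypothesis of (3) holds for all curves on K3, abelian, Enriques and del Pezzo surfaces. It also holds for all spectral curves.

\begin{cor}\label{cor:hitchin}
Let $\mathcal L$ be a line bundle on $C$ of degree $\geq2g-2$ and let $(r,d)=1$. Let $a$ be any point of the Hitchin base $\bigoplus_{i=1}^rH^0(\mathcal L^i)$, and let $\beta$ be its spectral curve in the total space of $\mathcal L$. The number of stable $\mathcal L$-twisted Higgs bundles of rank $r$ and degree $d$ with characteristic polynomial $a$ is the right hand side of \eqref{eq:main}, or of \eqref{eq:general} if Frobenius acts non-trivially on the graph. Over $\CC$, the $E$-polynomial of the Hitchin fiber over $a$ is obtained from \eqref{eq:main} by setting $q=xy$ and $\alpha_{v,i}=x$.
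\end{cor}

Singular Hitchin fibers need not have pure cohomology. So we obtain their weight polynomials, and we do not claim a formula for their Betti numbers.

Several cases were known. The one-vertex series with $b<0$ was used by Mozgovoy and O'Gorman \cite{MO} to count all twisted Higgs bundles, and parabolic Higgs bundles were counted in \cite{M3}. These results concern the whole moduli space, or by duality its nilpotent cone. Fibers over reduced spectral curves are governed by weighted orbital integrals \cite{CL}, and Kivinen and Tsai \cite{KT} computed orbital integrals of tamely ramified regular semisimple elements. For local counts of modules of higher rank over plane curve singularities see \cite{CP,Ob,EH}, and for the node see \cite{HJO}. Independence of $d$ is known for several kinds of surfaces by other methods \cite{MaS,KK,COW}. We are not aware of an earlier formula for the number of stable sheaves on a general singular non-reduced curve.

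The proof counts sheaves whose pullback to the normalization of $\Sigma$ has no quotient of negative degree. Measuring a module by its pullback to the normalization is also the basis of \cite{CP}. This count behaves simply under blowing up, by an argument in the spirit of Nakajima and Yoshioka \cite{NY}. For normal crossings it factors into Schiffmann's terms and eigenvalues of Hecke operators. The plan of blowing up until only Hopf links remain is that of Maulik \cite{Ma}, and $\Theta_{\lambda\mu}$ is a normalization of the refined Hopf link invariant of \cite{AS}. The analysis of poles adapts the graph expansion of \cite{M1}.

\section{Vertex series}
A coherent sheaf on a smooth projective curve is \emph{nonnegative} if it has no quotient bundle of negative degree. For a module $\tau$ of finite length $|\tau|$ over a discrete valuation ring with finite residue field, let
\[
\Phi_\tau[X]=\sum_{0=\tau_0\subset\tau_1\subset\cdots\subset\tau}\ \prod_ix_i^{|\tau_i/\tau_{i-1}|}
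\]
be the symmetric function counting exhaustive chains of submodules. It satisfies
\begin{equation}\label{eq:coproduct}
\Phi_\tau[X+Y]=\sum_{\tau'\subset\tau}\Phi_{\tau'}[X]\,\Phi_{\tau/\tau'}[Y].
\end{equation}

We quote two theorems. Our partitions list the sizes of Jordan blocks, so they are conjugate to those of \cite{M3}. Our bundles are dual to the ones used there.

\begin{thm}[Schiffmann, Mellit]\label{thm:counts}
There are rational functions $\widehat\Omega^g_\lambda(q,z,\alpha)$ with the following properties.
\begin{enumerate}
\item For a smooth projective geometrically connected curve over $\FF_q$, the expansion of $\widehat\Omega^g_\lambda$ in $z$ is $\sum z^{\deg E}/|\Aut(E,\theta)|$. The sum is over nonnegative bundles $E$ with a nilpotent endomorphism $\theta$ of generic Jordan type $\lambda$.
\item The ratio $\widehat\Omega^g_\lambda/\Omega^0_\lambda$ is a Laurent polynomial, equal to $1$ if $g=0$.
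\item If $x$ is a rational point, inserting $\Phi_{(E|_x,\theta|_x)}[X]$ in the sum multiplies it by $\tilde H_\lambda[X]$.
\end{enumerate}
\end{thm}
For (1) see \cite{Sch,MS}. For (2) see \cite[Corollary 4.3 and proof of Theorem 5.2]{M2}, and for (3) see \cite[\S5]{M3}.

Let $R$ be $\QQ(q)[z^{\pm1},\alpha^{\pm1}]$, possibly with free $\lambda$-ring generators adjoined. A series is \emph{admissible} if it equals $\pExp[L/(1-z)]$, where $L$ has coefficients in $R$. Two admissible series are \emph{congruent} if their $L$'s agree at $z=1$.

\begin{thm}[Mellit]\label{thm:admissible}
\begin{enumerate}
\item The series $\sum_\lambda\Omega^g_\lambda T^{|\lambda|}\prod_{i=0}^k\tilde H_\lambda[X_i]$ and the same series with $\widehat\Omega^g_\lambda$ are admissible and congruent.
\item The linear operators $\tilde H_\lambda\mapsto\nabla_\lambda^{\pm1}\tilde H_\lambda$ and $\tilde H_\lambda[X]\mapsto\pExp[YB_\lambda^*]$ preserve admissibility.
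\end{enumerate}
\end{thm}
Admissibility of the first series is the main theorem of \cite{M1}. The rest of (1) is \cite[Lemma 5.1 and proof of Theorem 5.2]{M2}, with $X_1,\ldots,X_k$ put in the base ring; see also \cite[\S7]{M3}. For (2) see \cite[Corollaries 6.3, 6.4]{M1} and \cite[proof of Lemma 5.1]{M2}.

\begin{lem}\label{lem:vertex}
For all $g,k\geq0$ and $b\in\ZZ$, the series
\[
\sum_\lambda\Omega^g_\lambda\,\nabla_\lambda^{-b}\,T^{|\lambda|}\pExp[YB^*_\lambda]\prod_{i=1}^k\tilde H_\lambda[1+X_i]
\]
and the same series with $\widehat\Omega^g_\lambda$ are admissible and congruent. The coefficients of their $L$'s can be specialized at any prime power $q$.
\end{lem}
\begin{proof}
In Theorem \ref{thm:admissible}(1), apply the operators of part (2) to $X_0$ and substitute $1+X_i$ for $X_i$. This proves admissibility.

Write the two initial $L$'s as $L_0$ and $L_0+(1-z)L_1$. Apply the same operations to $\pExp[(L_0+UL_1)/(1-z)]$, where $U$ is a new free generator. The result is admissible, and our two series are its specializations at $U=0$ and $U=1-z$. Since $p_j[1-z]$ vanishes at $z=1$, they are congruent.

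By Theorem \ref{thm:counts}(2), every denominator divides a product of binomials $z^i-q^j$. A denominator which depends only on $q$ therefore vanishes only at roots of unity.
\end{proof}

\begin{example}
Two lines in $\PP^2$ give one edge with $g=0$ and $b=1$ at both ends. Using $\Theta_{\lambda,(1)}=\Xi_\lambda$ we find
\[
H_{(1,0)}=-1,\qquad H_{(2,0)}=H_{(1,1)}=\frac1{qz},\qquad H_{(2,1)}=-\frac{q+z+qz}{q^3z^3}.
\]
So \eqref{eq:main} gives $1$ for a line and for both degenerate conics, and $2q+1$ for the cubic $x^2y=0$. This is as expected, because the moduli space of stable sheaves of degree $3$ with $\chi=1$ is the universal cubic.
\end{example}

\section{Nonnegative sheaves}
From now on nothing is assumed about fields of definition. By a sheaf we mean a coherent sheaf on $S$ supported on $\Sigma$. It is pure if it has no nonzero subsheaf of finite length. After compactifying we may assume that $S$ is projective. Euler characteristics and intersection numbers are taken over the ground field.

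Let $C_v$ be the irreducible components of $\Sigma$. Let $f_v$ be the number of geometric components of $C_v$, and put $b_v=C_v^2/f_v\in\ZZ$. For $\beta=\sum n_vC_v$ we set $T^\beta=\prod T_v^{n_v}$ and
\[
\sgn(\beta)=(-1)^{\sum n_vb_v},\qquad\epsilon(\beta)=\sgn(\beta)\,q^{-\beta(\beta+K_S)/2}.
\]
The stalk of a sheaf at the generic point of $C_v$ is a module of finite length over a discrete valuation ring. The corresponding partition is the \emph{generic type} of the sheaf along $C_v$.

Each series $Z$ that we attach to $(S,\Sigma)$ has a version $Z_{(n)}$ over $\FF_{q^n}$. Let $\pi:S_{\FF_{q^n}}\to S$ be the projection. Over $\FF_{q^n}$ we use $h(\gamma)=h(\pi_*\gamma)/n$. With $\mu$ the M\"obius function, put
\[
\psi_n(T^\gamma z^d)=T^{\pi_*\gamma}z^{nd},\qquad
\pLog Z=\sum_{n\geq1}\frac{\mu(n)}n\,\psi_n\log Z_{(n)}.
\]
Only finitely many $n$ contribute to a given $T^\beta$. Now \eqref{eq:A} defines $A^+_{\beta,d}$ and $A^{ss}_{\beta,d}$ in general.

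By Riemann--Roch, $\chi(F'',F')=-[F']\cdot[F'']$. Also $\epsilon(\beta+\gamma)=\epsilon(\beta)\epsilon(\gamma)q^{-\beta\gamma}$. This gives the following rule. Suppose that
\[
\Ext^2(F'',F')=\Hom(F',F''\otimes K_S)^*=0,
\]
and that $F'$ is recovered canonically from every extension $F$ of $F''$ by $F'$. Then, summing over the isomorphism classes of such $F$,
\begin{equation}\label{eq:hall}
\sum_F\wt(F)=\wt(F')\wt(F'').
\end{equation}

Call a sheaf \emph{nonnegative} if its pullback to the normalization of every $C_v$ is nonnegative. Pullback is right exact, so this class is closed under quotients and extensions. Put
\[
Z=\sum_{F\text{ pure, nonnegative}}\wt(F).
\]

\begin{lem}\label{lem:bounded}
For each $\beta$ there is $c>0$ with the following property. Let $F$ be pure with $[F]\leq\beta$. If all its Harder--Narasimhan slopes are $\geq c$, then $F$ is nonnegative. If $F$ is nonnegative, then all its slopes are $\geq-c$.
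\end{lem}
\begin{proof}
Let $\nu$ be the normalization map of $C_v$. Suppose $\nu^*F$ has a quotient bundle $Q$ of negative degree. The image of $F\to\nu_*Q$ is a nonzero pure quotient of $F$, and it has finite colength in $\nu_*Q$. So its slope is bounded above in terms of $\beta$. This proves the first claim.

Quotients of nonnegative sheaves are nonnegative. So for the second claim it is enough to bound $\chi(F)$ from below. The ideal $\cO(-\beta)$ kills $F$. Hence $F$ has a filtration of bounded length whose factors are quotients of sheaves $F(-\gamma)|_{C_v}$ with $0\leq\gamma\leq\beta$. Let $Q$ be such a factor modulo torsion, of rank $r$, and let $\tilde Q$ be $\nu^*Q$ modulo torsion. Then $\deg\tilde Q\geq-r\,\gamma\cdot C_v$. Moreover $\mathfrak c\tilde Q\subset Q\subset\tilde Q$, where $\mathfrak c$ is the conductor. So $\chi(Q)$ is bounded below.
\end{proof}

Pure sheaves with given cycle and Euler characteristic, and with slopes bounded below, form a bounded family. So the coefficients of $Z$ and $Z^+$ are Laurent series in $z$.

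\begin{prop}\label{prop:compare}
The coefficient of each $T^\beta$ in $\pLog Z-\pLog Z^+$ is a Laurent polynomial in $z$.
\end{prop}
\begin{proof}
It is enough to prove this for the ordinary logarithm, over every finite field. Take $c$ from Lemma \ref{lem:bounded}, and increase it so that tensoring by $K_S$ changes slopes by at most $c$. We ignore all classes which are not $\leq\beta$.

Refine both series by replacing $T^{[F]}z^{\chi(F)}$ with $\prod_Gy_{[G],\chi(G)}$. Here $G$ runs over the Harder--Narasimhan factors of $F$, and the $y_{\gamma,d}$ are independent variables. Each variable has a slope. Consider a monomial $\prod_iy_{\gamma_i,d_i}$ with $\sum\gamma_i=\beta$. The number of its factors is bounded. So if $\sum d_i$ is large, one of two cases occurs.

In the first case all its slopes are $\geq c$. Sheaves with such slopes occur in both series, so the monomial has the same coefficient in both logarithms.

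In the second case its variables split into two non-empty groups, where the slopes in the upper group are $\geq c$ and exceed those in the lower group by more than $c$. Set all other variables to zero. Each remaining sheaf is canonically an extension of its lower part $F''$ by its upper part $F'$, and $\Hom(F',F''\otimes K_S)=0$. For either series, the extension is counted if and only if $F''$ is. By \eqref{eq:hall}, each series is the product of a series in the upper variables and a series in the lower ones. So the monomial occurs in neither logarithm.
\end{proof}

\section{Blowing up}
Let $p:S'\to S$ be the blow-up of finitely many closed points $x_i\in\Sigma$. Let $E=\sum E_i$ be the exceptional divisor, and let $\Sigma'=p^{-1}(\Sigma)$. We first dispose of the signs.

\begin{lem}\label{lem:sign}
The substitution $T^\beta\mapsto\dfrac{\epsilon(p^*\beta)}{\epsilon(\beta)}T^{p^*\beta}$ commutes with all $\psi_n$.
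\end{lem}
\begin{proof}
The number $\beta(\beta+K)$ is preserved by pullback, so only $\sgn$ matters. Let $\sigma$ be the Frobenius and let $\gamma$ be a divisor over $\FF_{q^n}$. We claim that $\sgn(\pi_*\gamma)/\sgn(\gamma)$ is $1$ for odd $n$ and $(-1)^{\gamma\cdot\sigma^{n/2}\gamma}$ for even $n$. These expressions do not change under $p^*$, so the lemma follows.

Both sides of the claim are multiplicative in $\gamma$. So let $\gamma$ be irreducible with $f$ geometric components, one of which is $D$. Put $a_j=D\cdot\sigma^jD=a_{-j}$ for $j\in\ZZ/nf$. The exponent of $-1$ in the ratio is $\sum_{n\nmid j}a_j$. Pair $j$ with $-j$. Modulo $2$ the sum becomes $a_{nf/2}$ if $n$ is even and $f$ is odd, and $0$ otherwise. For even $n$ the same is true of $\gamma\cdot\sigma^{n/2}\gamma=f\sum_{j\equiv n/2\ (n)}a_j$.
\end{proof}

We allow additional weights. Suppose that over each $\FF_{q^n}$, and for each component $v$ of $\Sigma$, we have a function $\rho_v$ from partitions to $\CC((z))$ with $\rho_v(\varnothing)=1$. Define $Z^\rho_S$ like $Z$, with the extra factor $\prod\rho_v(\lambda_v)$ for sheaves of generic types $\lambda_v$. Define $Z^\rho_{S'}$ using $\rho_v$ on the strict transforms and $1$ on the exceptional curves.

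\begin{prop}\label{prop:blowup}
For every $\beta\neq0$ we have
\[
\frac{[T^\beta]\pLog Z^\rho_S}{\epsilon(\beta)}=\frac{[T^{p^*\beta}]\pLog Z^\rho_{S'}}{\epsilon(p^*\beta)}.
\]
\end{prop}
\begin{proof}
Let $\cE$ be the class of nonnegative sheaves supported on $E$, pure or not. It is closed under quotients and extensions. Since $K_{S'}|_E=\cO_E(-1)$, it is also closed under tensoring by $K_{S'}^{-1}$.

A pure sheaf $G$ on $S'$ has a largest subsheaf $G'\in\cE$. The quotient $G''$ satisfies $\Hom(\cE,G'')=0$. In particular $G''$ is pure and $\Ext^2(G'',G')=0$. Moreover $G$ is nonnegative if and only if $G''$ is. By \eqref{eq:hall},
\[
Z^\rho_{S'}=Z'Z'',
\]
where $Z'$ counts the pure sheaves in $\cE$, and $Z''$ counts the pure nonnegative $G''$ with $\Hom(\cE,G'')=0$.

For such $G''$ we have $\Hom(G'',\cO_E(-1))=0$ and $\Ext^2(G'',\cO_E(-1))=\Hom(\cO_E,G'')^*=0$. Hence
\begin{equation}\label{eq:face}
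[G'']\cdot E=\dim\Ext^1(G'',\cO_E(-1))\geq0.
\end{equation}
We claim that $p^*$ is an equivalence from the pure nonnegative sheaves on $S$ to those $G''$ with $[G'']\cdot E=0$.

Suppose $[G'']\cdot E=0$. Then $R\Hom(G'',\cO_E(-1))=0$. By Orlov's decomposition $D^b(S')=\langle\cO_{E_i}(-1),Lp^*D^b(S)\rangle$, see \cite{Or}, we have $G''=Lp^*F$ with $F=Rp_*G''$. Since $p^*\mathcal H^1(F)=\mathcal H^1(G'')=0$, the complex $F$ is a sheaf. It is pure because $\Hom(\cO_{x_i},F)=\Hom(\cO_{E_i},G'')=0$. It is nonnegative because a curve and its strict transform have the same normalization.

Conversely, let $F$ be pure and nonnegative. Locally it is the cokernel of an injective square matrix. So $Lp^*F=p^*F$ is pure with cycle $p^*[F]$, and it has the same Euler characteristic and automorphisms as $F$. It is trivial on each $E_i$, hence nonnegative. Suppose it has a nonzero subsheaf $G'\in\cE$. The last nonzero $I_E^jG'$ is a quotient of $G'|_E(j)$, so it is a globally generated $\cO_E$-module. This contradicts
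\[
\Hom(\cO_E,p^*F)=\Ext^2(p^*F,\cO_E(-1))^*=\Ext^2(F,Rp_*\cO_E(-1))^*=0.
\]
The claim is proved.

So the part of $Z''$ in classes orthogonal to $E$ is obtained from $Z^\rho_S$ by the substitution of Lemma \ref{lem:sign}. By \eqref{eq:face}, taking this part commutes with $\log$. The series $\log Z'$ has no terms in such classes. All of this holds over each $\FF_{q^n}$, and $\pi_*\gamma=p^*\beta$ forces $\gamma$ to be orthogonal to $E$. Now apply Lemma \ref{lem:sign}.
\end{proof}

\section{Normal crossings}
In this section $\Sigma$ has simple normal crossings: the $C_v$ are smooth, they meet transversally, and no three have a common point. Let $g_v$ and $\alpha_v$ be the genus and half of the Frobenius eigenvalues of $C_v$ over its field of constants $\FF_{q^{f_v}}$. Over extensions we use powers of the same half. An \emph{edge} $e=vw$ is a closed point of $C_v\cap C_w$, and $f_e$ is its degree. Put
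\begin{multline*}
\Omega_\Sigma=\sum_{(\lambda_v)}\prod_v\Omega^{g_v}_{\lambda_v}(q^{f_v},z^{f_v},\alpha_v)\,\nabla_{\lambda_v}(q^{f_v},z^{f_v})^{-b_v}\,T_v^{|\lambda_v|}\\
\times\prod_{e=vw}\Theta_{\lambda_v\lambda_w}(q^{f_e},z^{f_e}),
\end{multline*}
and define $\widehat\Omega_\Sigma$ in the same way from the $\widehat\Omega^g_\lambda$.

\begin{prop}\label{prop:snc}
The substitution $T_v\mapsto(qz)^{\chi(\cO_{C_v})}T_v$ turns $\widehat\Omega_\Sigma$ into $Z$. The term indexed by $(\lambda_v)$ becomes the contribution of the sheaves with these generic types.
\end{prop}

We begin with a single smooth component $D$, of genus $g$, with normal bundle $N$ of degree $b$. We take $D$ geometrically connected. This loses nothing, since the formal neighborhood of $C_v$ is isomorphic to that of one of its components over $\FF_{q^{f_v}}$; the effect is to replace $q,z$ by $q^{f_v},z^{f_v}$. Fix a partition $\lambda$ of $n$, and put $r_k=\lambda'_{k+1}$ and $m_j=r_{j-1}-r_j$.

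\subsection{Chains}
We use the stratification of \cite{Sch,MS}, and check that it works on any surface. For a pure sheaf $G$ supported on $D$, let $V(G)$ be $G|_D$ modulo torsion. Put
\[
G^0=G,\qquad G^{k+1}=\ker\big(G^k\to V(G^k)\big),\qquad W_k=V(G^k)\otimes N^k.
\]
Multiplication by the equation of $D$ gives generically surjective maps of bundles $W_0\to W_1\to\cdots$. We call such a sequence a \emph{chain}. The generic type of $G$ is $\lambda$ exactly when $W_k$ has rank $r_k$ for all $k$. The mass of a groupoid is the sum of $1/|\Aut|$ over its isomorphism classes.

\begin{lem}\label{lem:lifts}
Fix a chain $W$ with these ranks. The groupoid of pure sheaves $G$, together with an isomorphism of their chain with $W$, has mass
\[
q^{\,b\sum_{k<j}r_kr_j-\sum_k\chi_D(W_k,W_{k+1})}.
\]
For the corresponding probability measure, the isomorphism classes of the completed stalks of $G$ at distinct points are independent. The law of the stalk at $x$ depends only on the completion of $W$ at $x$.
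\end{lem}
\begin{proof}
We build $G^k$ by descending induction on $k$. Suppose $G'=G^{k+1}$ is given, and put $V=W_k\otimes N^{-k}$. On $S$ we have $\sExt^2(V,G')=0$ and
\[
\sExt^1(V,G')=V^*\otimes G'|_D\otimes N.
\]
Let $\mathcal T$ be the torsion subsheaf of $\sExt^1(V,G')$. There are surjections
\[
\Ext^1(V,G')\to H^0(\sExt^1(V,G'))\to\Hom(W_k,W_{k+1}),
\]
with kernels $H^1(\sHom(V,G'))$ and $H^0(\mathcal T)$. Their composition sends an extension to the map induced by the equation of $D$. If this map is generically surjective, then the extension $G^k$ satisfies $V(G^k)=V$.

So the allowed extensions form one fiber of the composition. Each has automorphism group $\Hom(V,G')$, so their mass is $q^{h^0(\mathcal T)-\chi(\sHom(V,G'))}$. We have
\[
\chi(\sHom)-\chi(\sExt^1)=-[V]\cdot[G'],\qquad
\chi(\sExt^1)=h^0(\mathcal T)+\chi_D(W_k,W_{k+1}).
\]
Thus the exponent is $b\,r_k\sum_{j>k}r_j-\chi_D(W_k,W_{k+1})$, whatever $G'$ is. This gives the mass.

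The section of $\sExt^1$ is uniformly distributed on a coset of $H^0(\mathcal T)=\bigoplus_x\mathcal T_x$. Its germs are therefore independent, and each is uniform among the lifts of the germ of $W_k\to W_{k+1}$. The germ at $x$ classifies the completed extension. The remaining claims follow by induction.
\end{proof}

Let $\varphi$ be a function on bundles of rank $r_0$ on $D$, supported on bundles whose slopes are bounded below. Put
\[
I(\varphi)=\sum_{G\text{ of generic type }\lambda}\wt(G)\,\varphi(V(G)).
\]
A \emph{flagged bundle} $V^\bullet$ is a bundle $V$ with subbundles $0=V^0\subset V^1\subset\cdots$ such that $V^j/V^{j-1}$ has rank $m_j$. If these quotients have degrees $\delta_j$, put
\[
w(V^\bullet)=z^{\sum_jj\delta_j}\,q^{\sum_{i<j}(m_j\delta_i-m_i\delta_j)}.
\]

\begin{lem}\label{lem:factor}
\begin{enumerate}
\item Up to a factor independent of $\varphi$, the series $I(\varphi)$ equals $\sum_{V^\bullet}w(V^\bullet)\varphi(V)/|\Aut V^\bullet|$.
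\item If $\varphi$ is the indicator function of the nonnegative bundles, then $I(\varphi)=(qz)^{n(1-g)}\nabla_\lambda^{-b}\,\widehat\Omega^g_\lambda\,T^n$.
\item Choose smooth branches transverse to $D$ at finitely many distinct closed points $x$, of degrees $f_x$. Let $\tau_x(G)$ be the restriction of $G$ to the branch at $x$. Inserting $\prod_x\Phi_{\tau_x(G)}[X_x]$ in $I(\varphi)$ multiplies it by $\prod_x\tilde H_\lambda[X_x;z^{f_x},q^{f_x}]$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\sum_{k<j}r_kr_j=\binom n2-\sum_\square l(\square)$ and $\sum_kkr_k=\sum_\square a(\square)$. Also
\[
\epsilon(nD)=(-1)^{nb}q^{n(1-g)-b\binom n2},\qquad
\chi(G)=n(1-g)+\sum_k(\deg W_k-bkr_k).
\]
So Lemma \ref{lem:lifts} gives
\[
I(\varphi)=(qz)^{n(1-g)}\nabla_\lambda^{-b}\,T^n\sum_W\frac{z^{\sum\deg W_k}\,q^{-\sum\chi_D(W_k,W_{k+1})}}{|\Aut W|}\,\varphi(W_0).
\]
The last sum has finitely many terms for each power of $z$, and it does not involve $S$. Taking $S=D\times\mathbb A^1$ proves (2), because there $G$ is nonnegative if and only if the corresponding bundle $E$ is. Indeed, each $\theta^kE/\theta^{k+1}E$ is a quotient of $E/\theta E$.

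A chain determines the flag $V^j=\ker(W_0\to W_j)$ on $V=W_0$. To recover the chain from the flagged bundle, we choose at each closed point $x$ lattices $W_{k,x}\supset(V/V^k)_x$ for $k\geq1$, such that $W_{k,x}$ maps into $W_{k+1,x}$. Equality must hold at almost all $x$. By Riemann--Roch, the numerator in the last sum is a constant times
\[
w(V^\bullet)\prod_x\prod_{k\geq1}\big(zq^{r_{k+1}-r_{k-1}}\big)^{f_x\,|W_{k,x}/(V/V^k)_x|}.
\]
Flagged bundles are locally trivial. So the sum over the lattices is an Euler product which does not depend on $V^\bullet$. This proves (1).

By the second part of Lemma \ref{lem:lifts}, the insertion in (3) changes only the Euler factors at the chosen points. It multiplies the factor at $x$ by a symmetric function whose coefficients are series in $z^{f_x}$. This function depends only on $\lambda$ and on the residue field of $x$, because $D$ and the branch are coordinate axes in the completed local ring. We may therefore compute it on $\PP^1\times\mathbb A^1$ over that residue field, where it is given by Theorem \ref{thm:counts}(3).
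\end{proof}

\subsection{Random modifications}
Let $x\in D$ be a closed point of degree $f$, with completed local ring $\cO$ and fraction field $K$. Let $\tau$ be an $\cO$-module of finite length. A homomorphism $\phi:\tau\to V\otimes K/\cO$ defines a bundle $V_\phi\supset V$ with $V_\phi/V=\phi(\tau)$. Let $(\mathsf T_\tau\varphi)(V)$ be the average of $\varphi(V_\phi)$ over all $\phi$.

\begin{lem}\label{lem:hecke}
We have $I(\mathsf T_\tau\varphi)=\Phi_\tau[\Xi_\lambda(q^f,z^f)]\,I(\varphi)$.
\end{lem}
\begin{proof}
We write the proof for $f=1$. In general every length below is multiplied by $f$ where it occurs in an exponent.

Use Lemma \ref{lem:factor}(1). The flag on $V$ induces a flag on $V'=V_\phi$, whose graded pieces have degrees $\delta_j+e_j$ for some $e_j\geq0$. The sum for $I(\mathsf T_\tau\varphi)$ runs over pairs $V\subset V'$ of flagged bundles, and we regroup it according to $V'$.

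The parabolic group $P(K)$ of the flag acts transitively on lattices. The probability that $V_\phi=V'$ depends only on the $P(K)$-orbit of the pair of lattices at $x$. Within one orbit, the number of $V$ for a given $V'$, divided by the number of $V'$ for a given $V$, is the ratio of the volumes of the stabilizers of $V'$ and $V$. This ratio is the modulus character $q^{\sum_{i<j}(m_je_i-m_ie_j)}$. Its product with $w(V^\bullet)/w(V'^\bullet)$ is $z^{-\sum je_j}$. Hence $I(\mathsf T_\tau\varphi)$ is $I(\varphi)$ times the average of $z^{-\sum je_j}$ over $\phi$.

The number of injections $\tau\to(K/\cO)^m$ is $\Phi_\tau[q^m-1]$. Indeed, both quantities give $q^{m|\tau|}$ when summed over all quotients of $\tau$, the second by \eqref{eq:coproduct}.

Split the flag at $x$ and write $\phi=(\phi_j)$. Let $\tau_j=\phi^{-1}(V^j\otimes K/\cO)$ for $j\geq0$. Then $e_j=|\tau_j/\tau_{j-1}|$, and $\tau_{j-1}$ is the kernel of $\phi_j$ on $\tau_j$. Since $K/\cO$ is injective, the number of $\phi$ with a given filtration $\tau_\bullet$ is
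\[
\prod_{j\geq1}\Phi_{\tau_j/\tau_{j-1}}[q^{m_j}-1]\;q^{m_j|\tau/\tau_j|}.
\]
By \eqref{eq:coproduct}, the required average is
\begin{multline*}
q^{-r_0|\tau|}\,\Phi_\tau\Big[1+\sum_jz^{-j}q^{m_1+\cdots+m_{j-1}}(q^{m_j}-1)\Big]\\
=\Phi_\tau\Big[q^{-r_0}+\sum_jz^{-j}(q^{-r_j}-q^{-r_{j-1}})\Big].
\end{multline*}
The last alphabet is $q^{-r_0}+(1-q^{-1})\sum_{i\leq r_0}q^{1-i}z^{-\lambda_i}=\Xi_\lambda$.
\end{proof}

\subsection{Nodes}
\begin{proof}[Proof of Proposition \ref{prop:snc}]
Number the components. For a pure sheaf $F$, let $F_i$ be its largest subsheaf supported on $C_1\cup\cdots\cup C_i$. Then $G_i=F_i/F_{i-1}$ is pure and supported on $C_i$.

For $i\neq j$ we have $\sHom(G_j,G_i)=0$. So a sheaf with given graded pieces is the same thing as a collection of classes
\[
\xi_x\in\Ext^1_{\cO_{S,x}}(G_j,G_i),\qquad x\in C_i\cap C_j,\quad i<j.
\]
There are $q^{\sum_{i<j}[G_i]\cdot[G_j]}$ such collections. Therefore $Z$ is the sum, over all $(G_i)$, of $\prod_i\wt(G_i)$ times the probability that $F$ is nonnegative.

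Let $x\in C_i\cap C_j$ with $i<j$, and let $\tau_x$ be the stalk of $G_j|_{C_i}$ at $x$. Since $G_j$ has projective dimension at most one and no component along $C_i$, we have a surjection
\begin{multline*}
\Ext^1_{\cO_{S,x}}(G_j,G_i)\to\Ext^1_{\cO_{S,x}}(G_j,V(G_i))\\
=\Ext^1_{\cO_{C_i,x}}(\tau_x,V(G_i))=\Hom(\tau_x,V(G_i)\otimes K/\cO).
\end{multline*}
So the images $\phi_x$ of the $\xi_x$ are uniformly distributed and independent.

Modulo torsion, $F|_{C_i}$ agrees with $(F/F_{i-1})|_{C_i}$. The latter is an extension of $\bigoplus\tau_x$ by $G_i|_{C_i}$, where $x$ runs over the intersections of $C_i$ with later components. So $F|_{C_i}$ modulo torsion is the modification of $V(G_i)$ by these $\phi_x$. Let $\varphi_i$ be the indicator function of the nonnegative bundles on $C_i$. The probability that $F$ is nonnegative is then
\[
\prod_i\Big(\prod_{j>i}\ \prod_{x\in C_i\cap C_j}\mathsf T_{\tau_x}\,\varphi_i\Big)\big(V(G_i)\big).
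\]

Fix the generic types $\lambda_i$, and sum over $G_1$, then over $G_2$, and so on. When we sum over $G_i$, Lemma \ref{lem:hecke} replaces $\mathsf T_{\tau_x}$ by $\Phi_{\tau_x}[\Xi_{\lambda_i}(q^{f_x},z^{f_x})]$. When we later sum over $G_j$, Lemma \ref{lem:factor}(3) replaces this factor by $\Theta_{\lambda_j\lambda_i}(q^{f_x},z^{f_x})$. What remains for each component is given by Lemma \ref{lem:factor}(2).
\end{proof}

\section{Poles and the main result}
\begin{prop}\label{prop:poles}
Let $\Sigma$ have simple normal crossings. The coefficients of each $T^\beta$ in $(1-z)\pLog\Omega_\Sigma$ and in $(1-z)\pLog\widehat\Omega_\Sigma$ are Laurent polynomials in $z$. They agree at $z=1$.
\end{prop}
\begin{proof}
\emph{Step 1: orientation.} The substitution in Proposition \ref{prop:snc} commutes with the $\psi_n$. It turns $\widehat\Omega_\Sigma$ into $Z$. It turns $\Omega_\Sigma$ into $Z^\rho$, where $\rho_v(\lambda)$ is the value of $\Omega_\lambda^{g_v}/\widehat\Omega_\lambda^{g_v}$ at $(q^{f_v},z^{f_v},\alpha_v)$. The denominator is a non-empty count, so it is not zero. For curves of genus $0$ we have $\rho_v=1$. By Proposition \ref{prop:blowup} we may therefore blow up all the nodes.

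Each edge now lies on one new exceptional curve, and it is rational over the field of constants of that curve. So we may assume that the edges are oriented, with $f_e=f_v$ whenever $v$ is the source of $e$.

\emph{Step 2: diagrams.} Let $\Omega$ be either of the two series. Introduce variables $x_{e,m}$, $y_{e,m}$ for the positive multiples $m$ of $f_e$. Put
\[
y_{v,m}=\sum_{e\text{ with target }v,\ f_e\mid m}\frac{f_e}{f_v}\,y_{e,m}.
\]
For a vertex $v$, take the series $\pExp[L_v/(1-z)]$ of Lemma \ref{lem:vertex}, with one alphabet $X_e$ for each edge with source $v$. For $f_v\mid n$, let $L_{v,n}$ be obtained from $L_v$ by the substitutions
\[
(q,z,\alpha,T)\mapsto(q^n,z^n,\alpha_v^{n/f_v},T_v^{n/f_v}),\qquad p_j[X_e]\mapsto x_{e,jn},\qquad p_j[Y]\mapsto y_{v,jn}.
\]
For a polynomial $P$ we have $e^{c\,\partial_x\partial_y}P(x)e^{ty}|_{x=y=0}=P(ct)$. So the definition of $\Theta$ gives
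\[
\Omega=\exp\Big(\sum_{e,m}c_{e,m}\,\partial_{x_{e,m}}\partial_{y_{e,m}}\Big)
\exp\Big(\sum_{v,n}\frac{f_v}n\,\frac{L_{v,n}}{1-z^n}\Big)\Big|_{x=y=0},
\]
where $c_{e,m}=-\frac m{f_e}(1-q^{-m})(1-z^{-m})$.

By Wick's theorem, $\log\Omega$ is a sum over connected diagrams. A point of a diagram has a label $(v,n)$ and contributes a Laurent polynomial in $z$ divided by $1-z^n$. A line has a label $(e,m)$ and contributes $c_{e,m}$. If the line is attached to the point, then $n\mid m$. Only finitely many diagrams contribute to a given $T^\beta$, because $L_v$ is divisible by $T$ and each of its $T$-coefficients is a polynomial in the $X_e$.

\emph{Step 3: residues.} It follows that the poles of $\log\Omega$ in $\CC^*$ are roots of unity. Let $\omega$ have order $N$, and call a point of a diagram singular if $N\mid n$. Every line attached to a singular point vanishes at $\omega$. If the diagram has a non-singular point, root a spanning tree there. Each singular point then has its own vanishing line, and there is no pole. There is also no pole if all points are singular and the diagram has a cycle. So the pole at $\omega$ is at most simple, and it comes from the trees whose labels are all divisible by $N$.

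Put $z=\omega e^{-\hbar}$. For $N\mid n$ and $N\mid m$ we have $1-z^n\sim n\hbar$ and $c_{e,m}\sim\hbar\,m^2(1-q^{-m})/f_e$. The sum over trees is the critical value of the action. Thus the polar part of $\log\Omega$ is $\hbar^{-1}$ times the critical value of
\[
\cW_N=\sum_{v,\ N\mid n}\frac{f_v}{n^2}\,L_{v,n}\big|_{z=1}-\sum_{e,\ N\mid m}\frac{f_e}{m^2}\,\frac{x_{e,m}\,y_{e,m}}{1-q^{-m}}.
\]
The critical equations express each variable as a series in the ideal generated by the $T_v$. So there is a unique formal critical point. By Lemma \ref{lem:vertex}, $\cW_N$ is the same for $\Omega_\Sigma$ and $\widehat\Omega_\Sigma$. Hence their logarithms have the same polar parts, over every finite field. It remains to show that $\pLog\Omega$ is regular at $\omega$ when $N>1$.

\emph{Step 4: extension of the field.} Let $\cW'$ be the function $\cW_1$ for $\Sigma_{\FF_{q^N}}$, with $T^\gamma$ replaced by $T^{\pi_*\gamma}$. Since $z^N=e^{-N\hbar}$, the polar part of $\psi_N\log\Omega_{(N)}$ at $\omega$ is $(N\hbar)^{-1}$ times the critical value of $\cW'$.

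The Galois group permutes the variables of $\cW'$ and preserves $\cW'$, so it fixes the unique critical point. We may therefore restrict to the invariant locus. It is given by $x_{e',m}=x_{e,Nm}$ and $y_{e',m}=y_{e,Nm}$ for $e'$ above $e$. Now $y_{v,m}$ is the sum of the $y_{e,m}$ over the incoming geometric nodes which lie on one geometric component of $C_v$ and are defined over $\FF_{q^m}$. So on this locus $y_{v',m}=y_{v,Nm}$, and $L_{v',n}=L_{v,Nn}$ at $z=1$, for $v'$ above $v$. Moreover $\sum f_{v'}=f_v$ and $\sum f_{e'}=f_e$. Hence $\cW'$ restricts to $N^2\cW_N$. We conclude that
\[
\log\Omega-\tfrac1N\,\psi_N\log\Omega_{(N)}\quad\text{is regular at }\omega.
\]

Apply this over $\FF_{q^n}$, at the point $\omega^n$. It shows that $\frac1n\psi_n\log\Omega_{(n)}$ has the same polar part at $\omega$ as $\frac1\ell\psi_\ell\log\Omega_{(\ell)}$, where $\ell=\operatorname{lcm}(n,N)$. If $N>1$, then for each $\ell$
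\[
\sum_{n:\ \operatorname{lcm}(n,N)=\ell}\mu(n)=0,
\]
as one sees by adding or removing a fixed prime factor of $N$. So the polar parts cancel in $\pLog\Omega$.
\end{proof}

We can now state the result without any condition on fields of definition.

\begin{thm}\label{thm:general}
Let $S$ be a smooth quasi-projective surface over $\FF_q$, and let $\Sigma\subset S$ be a reduced projective curve. Let $p:S'\to S$ be a sequence of blow-ups of closed points over $\Sigma$ such that $\Sigma'=p^{-1}(\Sigma)=\bigcup C_v$ has simple normal crossings. Let $\beta\neq0$ be an effective divisor supported on $\Sigma$, and write $p^*\beta=\sum n_vC_v$. Then
\[
H(z)=(q-1)(1-z)\,[T^{p^*\beta}]\pLog\Omega_{\Sigma'}
\]
is a Laurent polynomial, and for all $d\gg0$
\begin{equation}\label{eq:general}
A^+_{\beta,d}=(-1)^{\sum_vn_vb_v}\,q^{\sum_vf_vb_v\binom{n_v}2+\sum_{e=vw}f_en_vn_w}\,H(1).
\end{equation}
If $K_S\cdot C\leq0$ for each component $C$ of $\Sigma$, then $A^{ss}_{\beta,d}$ equals this number for all $d\in\ZZ$.
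\end{thm}
\begin{proof}
By Proposition \ref{prop:poles}, $H$ is a Laurent polynomial. By Propositions \ref{prop:snc} and \ref{prop:poles}, the coefficient of $T^{p^*\beta}$ in $(q-1)\pLog Z_{S'}$ is $P(z)/(1-z)$, where $P$ is a Laurent polynomial with
\[
P(1)=q^{\sum n_v\chi(\cO_{C_v})}H(1).
\]
For large $d$, the coefficient of $z^d$ in $P(z)/(1-z)$ is $P(1)$. Apply Proposition \ref{prop:blowup} to each blow-up, and then Proposition \ref{prop:compare}. We get $A^+_{\beta,d}=P(1)/\epsilon(p^*\beta)$ for $d\gg0$. By the adjunction formula this is \eqref{eq:general}.

Suppose $K_S\cdot C\leq0$ for all components. Then tensoring by $K_S$ does not increase the slope of any pure sheaf. So \eqref{eq:hall} applies to every step of a Harder--Narasimhan filtration, and $Z^+=\prod_{s\geq0}Z^{ss}_s$ over every $\FF_{q^n}$. Hence $A^{ss}_{\beta,d}=A^+_{\beta,d}$ for $d\geq0$.

For some $M>0$, the curve $\beta_{\rm red}$ has a line bundle of degree $Mh(C)$ on each component $C$. It lifts to the one-dimensional scheme $\beta$. All sheaves which enter $A^{ss}_{\beta,d}$ are modules over $\cO_\beta$ or its base changes. Tensoring them with this line bundle gives $A^{ss}_{\beta,d}=A^{ss}_{\beta,d+Mh(\beta)}$. So the formula holds for all $d$.
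\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Parts (2) and (3) are the case $f_v=f_e=1$ of Theorem \ref{thm:general}.

For (1), orient $\Gamma$ arbitrarily. Steps 2--4 in the proof of Proposition \ref{prop:poles} apply with $f_v=f_e=1$ and with $q,\alpha$ as variables. Here $\Omega_{(n)}$ is obtained by raising $q$ and $\alpha$ to the $n$-th power. They show that $H_{\Gamma,\bn}\in\QQ(q)[z^{\pm1},\alpha^{\pm1}]$. Exchanging $q$ with $z$ and conjugating all partitions preserves $\Omega^g_\lambda$, $\nabla_\lambda$ and $\Theta_{\lambda\mu}$. So $H_{\Gamma,\bn}$ is symmetric in $q$ and $z$, and it is therefore a Laurent polynomial. Its coefficients are integers, because all coefficients of $\Omega_\Gamma$ lie in the $\lambda$-ring $\ZZ[\alpha^{\pm1}]((q))((z))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hitchin}]
Let $S$ be the total space of $\mathcal L$, and let $h$ be the degree over $C$. Then $K_S$ is the pullback of $K_C\otimes\mathcal L^{-1}$, so it has degree $\leq0$ on every projective curve. The spectral correspondence identifies Higgs bundles with characteristic polynomial $a$ and pure sheaves with cycle $\beta$, and it preserves stability. The Euler characteristic $d+r(1-g)$ is prime to $h(\beta)=r$. So the number of stable objects is $A^{ss}_{\beta,d+r(1-g)}$, and Theorem \ref{thm:general} applies.

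Over $\CC$, spread out the Hitchin fiber and the resolution, with its components and nodes, over a finitely generated ring. For each $v$, the polynomial $H_{\Gamma,\bn}(q,1,\alpha)$ is a symmetric polynomial in the $\alpha_{v,i}+q/\alpha_{v,i}$. So it is an integer polynomial in $q^{\pm1}$ and the numbers of points of the symmetric powers of the $C_v$. After clearing a power of $q$, formula \eqref{eq:main} says that two integer combinations of varieties have equal point counts over all finite fields to which the ring maps. By Katz's theorem \cite[Appendix]{HRV}, they have the same $E$-polynomial.
\end{proof}

\end{document}
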